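# KPZ scaling of shocks without attractiveness via weighted entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider exclusion processes on $\mathbb Z$ with configuration-dependent jump rates, Bernoulli invariant measures and a strictly concave flux. Neither attractiveness nor integrability is assumed. Let $X(t)$ be the position of a shock between two densities in $(0,1)$. For deterministic initial data we show that the maximal deviation of the shock from its macroscopic path is $t^{1/3}$, up to logarithmic factors in both directions. For Bernoulli initial data we show that $X(t)$ is a linear function of the initial configuration up to an error $t^{1/3}\log^2t$, which extends the theorem of Ferrari and Fontes to all these models. The key step is a Hopf–Lax formula for the height function that holds on the KPZ scale for general initial data. It is proved with a relative entropy in which each site is weighted by an exponential of its height.

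## 1 Introduction

Consider a conservation law
$$\partial_tu+\partial_xf(u)=0,\qquad f''<0 .$$
Its entropy solution transports a jump from density $\lambda$ to density $\rho>\lambda$ at the speed $\sigma=(f(\rho)-f(\lambda))/(\rho-\lambda)$. When the equation describes a particle system, the position of this shock is random.

Work on the asymmetric simple exclusion process (ASEP) suggests a universal picture. Random initial data move the shock by $t^{1/2}$, through the particles and holes that it absorbs. Without initial randomness, the dynamics itself moves the shock by $t^{1/3}$, as predicted by Kardar–Parisi–Zhang (KPZ) scaling. The proofs for ASEP rest on a coupling that preserves the order of configurations. This property, attractiveness, can be destroyed by an arbitrarily small change of the rates. Here we prove the picture without it.

For $\eta\in\{0,1\}^{\mathbb Z}$, let $\eta^y$ be obtained by exchanging $\eta(y)$ and $\eta(y+1)$. Our process $(\eta_t)_{t\ge0}$ jumps from $\eta$ to $\eta^y$ at rate $c_y(\eta)$. The $c_y$ are the translates of one local function, and vanish if $\eta(y)=\eta(y+1)$. The current is $j_y=(\eta(y)-\eta(y+1))c_y$. Write $\nu_u$ for the Bernoulli product measure of density $u$, $E_u$ for its expectation, and $\chi(u)=u(1-u)$. We assume:

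* **(A1)** $c_y(\eta)+c_y(\eta^y)>0$ whenever $\eta(y)\ne\eta(y+1)$.
* **(A2)** The measures $\nu_u$ are invariant.
* **(A3)** The flux $f(u)=E_u[j_0]$ satisfies $f''<0$ on $[0,1]$.

The case $f''>0$ follows by reflection. One example is ASEP with arbitrary $\nu_u$-reversible local exchange rates added. Another is the Katz–Lebowitz–Spohn model [10]
$$c_y=\eta(y)(1-\eta(y+1))\big[1+\gamma(1-\eta(y-1)-\eta(y+2))\big],\qquad |\gamma|<1/3 .$$
It has flux $\chi(u)(1+\gamma(1-2u))$ and is attractive only for $\gamma=0$.

The height function is defined by $h(0,0)=0$ and $h(t,x)-h(t,x-1)=\eta_t(x)$. A jump from $y$ to $y+1$ lowers $h(t,y)$ by one, and the reverse jump raises it. We interpolate linearly in $x$.

Fix $0<\lambda<\rho<1$. Without attractiveness there is no second class particle to mark the shock, so we use the corner of the height function:
$$X(t)=\text{the leftmost minimizer of } h(t,x)-\tfrac{\lambda+\rho}2x\ \text{ on }\ |x-\sigma t|\le1+t .$$
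Let $D(x)=h(0,x)-\max(\lambda x,\rho x)$, and set
$$\mathcal P(t)=-D\big((\sigma-f'(\lambda))t\big),\qquad \mathcal H(t)=-D\big((\sigma-f'(\rho))t\big).$$
These are the excess numbers of particles and holes in the two initial intervals whose characteristics have entered the shock by time $t$.

**Theorem 1.** *Assume (A1)–(A3).*

*(a) If $\eta_0$ is deterministic and $D$ is bounded, then*
$$\lim_{t\to\infty}\mathbb P\Big(\frac{t^{1/3}}{\log^2t}\le\sup_{s\le t}|X(s)-\sigma s|\le t^{1/3}\log^2t\Big)=1 .$$

*(b) If the $\eta_0(x)$ are independent, with mean $\lambda$ for $x\le0$ and $\rho$ for $x>0$, then*
$$\lim_{t\to\infty}\mathbb P\Big(\sup_{s\le t}\big|(\rho-\lambda)(X(s)-\sigma s)-\mathcal H(s)+\mathcal P(s)\big|\le t^{1/3}\log^2t\Big)=1 .$$
*In particular, $s\mapsto t^{-1/2}(X(st)-\sigma st)$ converges in law to a Brownian motion with variance*
$$\frac{\chi(\lambda)(f'(\lambda)-\sigma)+\chi(\rho)(\sigma-f'(\rho))}{(\rho-\lambda)^2}.$$

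**Remark.** Part (a) identifies the exponent but not the limit law, which should be a weighted difference of two independent GOE Tracy–Widom variables. The logarithms are not optimal. Shocks involving the densities $0$ or $1$ are not covered.

### 1.1 Comparison with earlier results on shocks

For ASEP with Bernoulli data, Ferrari and Fontes [5] proved the approximation in (b) for the second class particle, with error $o(t^{1/2})$. For the totally asymmetric process with deterministic data, Ferrari, Ghosal and Nejjar [6] found the limit law on the scale $t^{1/3}$, and Ferrari and Nejjar [7] found the limit process.

Our starting point is Nejjar's paper [12]. It obtains KPZ statistics in a double limit for ASEP with general asymmetry, at a shock from density $0$ to density $1$. It also interprets them as a Ferrari–Fontes formula whose randomness is produced by the dynamics. Our lower bound in (a) follows this point of view.

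Away from shocks, ASEP converges to the KPZ fixed point [1], and the exponent $1/3$ is known for a class of stationary attractive processes [2]. All these works use attractiveness, as does Rezakhanlou's hydrodynamic limit [13]. The classical methods for non-attractive systems do not reach a shock at fixed rates (see the discussion in [4]). Yau's relative entropy method [16] needs a smooth solution, and the compensated compactness method of Fritz and Tóth [8] needs a diverging microscopic viscosity.

### 1.2 Heuristics and method of proof

The height should follow the viscosity solution of $\partial_th+f(\partial_xh)=0$. This is given by the Hopf–Lax formula
$$h^{\rm HL}(t,x)=\sup_y\Big[h(0,y)-t\,g\Big(\frac{x-y}t\Big)\Big],\qquad g(z)=\max_{0\le u\le1}(f(u)-zu),$$
where the supremum may be restricted to $(x-y)/t\in f'([0,1])$. We insert the exact microscopic initial data and show that the formula is correct down to the KPZ scale.

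**Theorem 2.** *For $\varepsilon,k>0$ there are $\varepsilon',C>0$ such that the following holds for $t\ge C$ and $x\in\mathbb Z$. Let $\eta_0$ have density in $[\varepsilon,1-\varepsilon]$ on every subinterval of $[x-t^2,x+t^2]$ of length at least $\varepsilon't$. Then*
$$\mathbb P\big(|h(t,x)-h^{\rm HL}(t,x)|>Ct^{1/3}\log^{5/3}t\big)\le t^{-k}.$$

The next theorem says that, ahead of the shock, the dynamics creates independent Bernoulli randomness on nearly the KPZ correlation length.

**Theorem 3.** *Let $\eta_0$ be as in Theorem 1(a). For each large integer $T$ there is an interval $\mathcal J$ of $\lfloor T^{2/3}\log^{-3}T\rfloor$ sites, within distance $T^{0.7}$ of $\sigma T+T^{3/4}$, with the following property. The law of*
$$\big((h(T,x))_{-T^{3/2}\le x\le\min\mathcal J-1},\ \eta_T|_{\mathcal J}\big)$$
*is within total variation distance $o(1)$ of the product of its first marginal with $\nu_\rho$.*

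To explain the method, let $\phi$ be a smooth solution of the Hamilton–Jacobi equation with slope close to $v$. Reveal $\eta_t$ from left to right. Let $v+m_x$ be the conditional mean of the next site, and let $\delta_x$ be, roughly, the conditional covariance of the next two sites. The usual relative entropy is comparable to $\sum_x\mathbb E\,m_x^2$. We multiply its $x$-th term by $w_x=e^{\theta(h-\phi)(t,x)}$, where $\theta$ is small. The time derivative then has the leading term
$$\theta\sum_x\frac{f''(v)}{12\chi(v)}\,\mathbb E\big[w_x(m_x^4+3m_x^2\delta_x+3\delta_x^2)\big].\tag{1}$$

The quadratic form in $(m^2,\delta)$ is positive definite, so (1) is negative and controls the correlations as well as the mean. What remains grows at rate $\theta^3$. Taking $\theta\approx t^{-1/3}$ shows that $\max_x(h-\phi)$ cannot rise by much more than $t^{1/3}$.

For the other direction, we condition the process to make this maximum fall. The same form then forces the weighted entropy to decay twice as fast as the total weight, which is impossible over a long fall.

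Several ingredients have precedents. We build on Yau's method [16], and site-by-site decompositions of entropy appear in Lu and Yau [11]. The $m^4$ term is Tartar's commutator, which De Lellis, Otto and Westdickenberg [3] obtain by testing one entropy inequality with a function of the potential. Weighted relative entropies for shocks in PDE are used by Kang and Vasseur [9]. Comparing entropy production with the cost of a change of measure is the idea of Jensen and Varadhan [15]. Seppäläinen [14] derived fluctuations at shocks from a Hopf–Lax formula in an attractive model.

### 1.3 Proof of Theorem 1

*Part (b) and the upper bound in (a).* Put $L=t^{1/3}\log^{5/3}t$. In both cases, with probability tending to one,
$$|D(x)-D(x')|\le C\sqrt{(1+|x-x'|)\log t}\qquad\text{for }|x|,|x'|\le2t^2,\tag{2}$$
by Hoeffding's inequality in case (b). Fix such initial data. Times $s\le t^{1/3}$ are covered by the definition of $X$, so let $t^{1/3}\le s\le t$.

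For $u\in\{\lambda,\rho\}$ put $g_u(z)=g(z)+uz-f(u)$. On $f'([0,1])$ this function is smooth and comparable to $(z-f'(u))^2$. We have
$$h^{\rm HL}(s,x)=\max_{u\in\{\lambda,\rho\}}\Big\{ux-sf(u)+\sup_y\Big[D(y)-s\,g_u\Big(\frac{x-y}s\Big)\Big]\Big\}.\tag{3}$$
By (2), the inner supremum is $D(x-f'(u)s)+O(L)$. Theorem 2 and a union bound give, simultaneously for all these $s$ and all $|x-\sigma s|\le1+s$,
$$h(s,x)=\max_{u\in\{\lambda,\rho\}}\{ux-sf(u)+D(x-f'(u)s)\}+O(L).$$
Hence $|X(s)-\sigma s|\le C\sqrt{t\log t}$. On that scale, (2) lets us replace $x$ by $\sigma s$ inside $D$, with error $O(t^{1/4}\log t)$. So $X(s)$ is within $O(L)$ of the point where the two lines cross:
$$(\rho-\lambda)(X(s)-\sigma s)=\mathcal H(s)-\mathcal P(s)+O(L).$$
This proves both upper bounds. Donsker's theorem gives the Brownian limit.

*The lower bound in (a).* Let $T=\lfloor t/2\rfloor$ and take $\mathcal J$ from Theorem 3. Put $y_u=\sigma(T+s)-f'(u)s$, with $s\asymp T^{3/4}$ chosen so that $y_\rho$ is the midpoint of $\mathcal J$. Then $y_\lambda<\sigma T$. Let
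$$D_T(y)=h(T,y)-\max_{u\in\{\lambda,\rho\}}(uy-Tf(u)).$$
By Theorem 2, $|D_T|\le CL$ on $[-T^2,T^2]$ with probability tending to one.

Now restart at time $T$, and apply Theorem 2 and (3) over the time $s$. The inner suprema are attained within $C\sqrt{Ls}\ll T^{3/5}$ of $x-f'(u)s$. Changing $x$ by $O(L)$ changes them by $O(LT^{3/5}/s)$. Since $X(T+s)-\sigma(T+s)=O(L)$, we obtain with probability tending to one
$$(\rho-\lambda)\big(X(T+s)-\sigma(T+s)\big)=\tilde D_\lambda-\tilde D_\rho+O(T^{0.3}),$$
where
$$\tilde D_u=\max_{|y-y_u|\le T^{3/5}}\Big[D_T(y)-s\,g_u\Big(\frac{\sigma(T+s)-y}s\Big)\Big].$$

Under the product law of Theorem 3, $\tilde D_\rho-\tilde D_\lambda$ is the number of particles in the first third of $\mathcal J$ plus an independent variable. That number is binomial, with standard deviation of order $T^{1/3}\log^{-3/2}T$. Therefore $\mathbb P(|\tilde D_\rho-\tilde D_\lambda|\le Ct^{1/3}\log^{-2}t)\to0$. ∎

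### 1.4 Poisson clocks and finite segments

We construct the process from Poisson clocks of rate $\max c_0$ on the bonds, with independent uniform marks deciding which jumps occur. We use two standard facts. Each fails with probability smaller than any power of $T$.

First, up to time $2T$, no bond in $[-T^3,T^3]$ rings more than $Cs+\log^2T$ times in any time interval of length $s$. Union bounds are therefore only needed over integer times.

Second, information travels at finite speed. Fix $R\ge2$ such that $c_y$, and the function $G_y$ of Section 2.2, depend only on sites $x$ with $|x-y|<R$. Let $N=T^2$. The *segment process* lives on $\{-N+1,\dots,N\}$ and uses the bonds $|y|\le N-R$. Its heights at $\pm N$ never change. Up to time $T$, its heights on $[-N/2,N/2]$ agree with those of the full process. From now on we work with the segment process.

Constants $c,C$ may depend on the rates and on how far the densities are from $0$ and $1$. They never depend on $T$, $N$ or $\theta$.

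### 1.5 Outline

Section 2 introduces the weighted entropy, states the main estimate and proves two lemmas. Section 3 proves the main estimate. Theorem 2 is proved in Section 4, and Theorem 3 in Section 5.

## 2 The weighted entropy

### 2.1 The main estimate

We start from a deterministic configuration and allow a conditioning. Let $\mathbb Q=\mathbb P(\,\cdot\mid\mathcal A)$, where $\mathcal A$ requires $\eta_t\in\Omega_i$ for all $t\in[i,i+1]$, for finitely many sets $\Omega_0,\Omega_1,\dots$. In Sections 2 and 3, $\mathbb E$ denotes expectation under $\mathbb Q$.

Let $\pi_t(\eta)$ be the probability of meeting the constraints from time $t$ on, starting from $\eta$. Under $\mathbb Q$ the process is Markov with rates $\hat c_y=c_y\pi_t(\eta^y)/\pi_t(\eta)$. Its law is continuous in $t$. Between consecutive integers it is smooth and has constant support. Define
$$\mathcal C(t)=\sum_y\mathbb E\Big[\hat c_y\log\frac{\hat c_y}{c_y}-\hat c_y+c_y\Big]\ge0 .$$
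This is the derivative of $\mathbb E\log\pi_t(\eta_t)$, so
$$\int\mathcal C\,dt=-\log\mathbb P(\mathcal A).\tag{4}$$
Without conditioning, $\mathcal C=0$.

Let $\phi(t,x)$ be Lipschitz, with $\varepsilon_0\le\partial_x\phi\le1-\varepsilon_0$ and $|\partial_t\phi|\le1/\varepsilon_0$. Let $\theta>0$ be small, and let $b(t)\in[\theta^2,1]$ satisfy $0\le\dot b\le\theta b^2$. A site $a$ is *regular* at time $t$ if $|a|<N-3R$ and, near $\{t\}\times[a-3R,a+3R]$, the function $\phi$ is smooth with
$$\partial_t\phi+f(\partial_x\phi)=0,\qquad|\partial_x^2\phi|\le\theta b,\qquad|\partial_x^3\phi|\le\theta^2b .\tag{5}$$

The weights are $w_x=e^{\theta(h(t,x)-\phi(t,x))}$. With $s_x=\phi(t,x)-\phi(t,x-1)$, they satisfy
$$w_x=w_{x-1}\big(1+\vartheta_x(\eta(x)-v_x)\big),\qquad v_x=\frac{e^{\theta s_x}-1}{e^\theta-1},\qquad\vartheta_x=(e^\theta-1)e^{-\theta s_x}.\tag{6}$$
Let $\mathcal F_x$ be generated by $\eta_t(z)$, $z\le x$. Then $w_x$ is $\mathcal F_x$-measurable, and it is unchanged by an exchange at any bond $y\ne x$. Put
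$$p_x=\mathbb Q(\eta_t(x+1)=1\mid\mathcal F_x),\qquad m_x=p_x-v_{x+1}.$$
Let $K(p,v)=p\log\frac pv+(1-p)\log\frac{1-p}{1-v}$, so that $K(p_x,v_{x+1})\asymp m_x^2$. With sums over $-N\le a<N$, define
$$\mathcal E=\sum_a\mathbb E[w_aK(p_a,v_{a+1})],\qquad Z=\sum_a\omega_a\mathbb E[w_a],\qquad\omega_a=\frac{10}{3\chi(v_{a+1})|f''(v_{a+1})|},$$
$$\mathcal G=\mathcal E+bZ,\qquad\mathcal R=\sum_{a\text{ not regular}}\mathbb E[w_a].$$
Note that $\theta^2Z\le\mathcal G\le CZ$.

**Proposition 2.1.** *There are $\theta_0,c,C>0$, depending only on the rates and on $\varepsilon_0$, with the following property. Let $\theta\le\theta_0$, and suppose that $\max_xw_x\le W(t)/2$ holds $\mathbb Q$-almost surely. Then there is a real function $\beta(t)$ such that, for almost every $t$,*
$$\dot{\mathcal G}\le-2\theta\beta_+\mathcal G-c\theta\,\mathcal G^2/Z+C\theta b\,\mathcal G+CW\mathcal C+C\mathcal R,\tag{7}$$
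$$|\dot Z+\theta\beta Z|\le C\theta bZ+\theta b^{-1}W\mathcal C+C\mathcal R .\tag{8}$$

### 2.2 Equilibrium identities

Invariance of $\nu_{1/2}$ means that $\sum_yE_{1/2}[(c_y(\eta^y)-c_y(\eta))\varphi]=0$ for every local $\varphi$. Expand the centered function $c_0(\eta^0)-c_0(\eta)$ in the Walsh basis. The coefficients of the translates of each basis element then sum to zero. Hence there are translates $G_y$ of a local function such that
$$c_y(\eta^y)-c_y(\eta)=G_{y+1}(\eta)-G_y(\eta).\tag{9}$$
Let $\Gamma(u)=E_u[G_0]$ and $\Gamma[U,u]=(\Gamma(U)-\Gamma(u))/(U-u)$. On the diagonal $U=u$,
$$\partial_U\Gamma[U,u]=\partial_u\Gamma[U,u]=\tfrac12\Gamma'',\qquad\partial_U^2\Gamma[U,u]=\tfrac13\Gamma''',\qquad\partial_U\partial_u\Gamma[U,u]=\tfrac16\Gamma'''.$$

**Lemma 2.2.** *Consider the product measure with density $U$ on the sites $\le i$ and density $u$ on the sites $>i$. The mean of $G_y$ is $\Gamma(u)$ if $i<y$, and $\Gamma(U)$ if $i\ge y$. For $i=y-1$, the mean of $j_y$ is $\chi(u)\Gamma[U,u]$. In particular, $f=\chi\Gamma'$.*

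*Proof.* Let $c^+$ and $c^-$ be the rates of the right and left jumps across the bond $y$, as functions of the other sites. The left side of (9) is $(\eta(y+1)-\eta(y))(c^+-c^-)$. Let $\mathsf G_i$ be the mean of $G_y$. Taking means in (9) shows that $\mathsf G_{i-1}-\mathsf G_i$ vanishes for $i\ne y$, and equals $(u-U)E[c^+-c^-]$ for $i=y$. This gives the first claim, and also $E[c^+-c^-]=\Gamma[U,u]$, which gives the second. ∎

### 2.3 Local equilibrium

Put $z_x=p_{x+1}-p_x$ and
$$\delta_x=\mathbb Q(\eta_t(x+1)=\eta_t(x+2)=1\mid\mathcal F_x)-p_x^2 .$$
Consider the conditional law of the three sites after $x$, given $\mathcal F_x$. Let $d_x$ be the squared Hellinger distance $\sum(\sqrt\cdot-\sqrt\cdot)^2$ between this law and its image under exchanging the first two sites. With $\epsilon_x=\mathbb E[z_x\mid\mathcal F_x]$, we have
$$|\epsilon_x|\le2\sqrt{d_x},\qquad\big|\mathbb E[\delta_{x+1}-\delta_x\mid\mathcal F_x]\big|\le C\,\mathbb E\big[\sqrt{d_x}+\sqrt{d_{x+1}}+z_x^2\mid\mathcal F_x\big].\tag{10}$$
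Indeed, in terms of the conditional probabilities $P$ of patterns, $\epsilon_x=P(01)-P(10)$, and the second drift equals $P(011)-P(110)-2p_x\epsilon_x-\mathbb E[z_x^2\mid\mathcal F_x]$.

Define
$$\Delta_a^2=\sum_{x=a}^{a+2R-2}\mathbb E[z_x^2\mid\mathcal F_a],\qquad r_a^2=\sum_{x=a}^{a+2R-2}\mathbb E\big[(\delta_{x+1}-\delta_x)^2+z_x^4+d_x\mid\mathcal F_a\big].$$
Let $q_a$ be the conditional law of the sites $a+1,\dots,a+2R$, given $\mathcal F_a$. Then
$$|\delta_a|\le\Delta_a,\qquad\Delta_a^2\le Cr_a,\qquad\|q_a-\nu_{p_a}\|_1\le C\Delta_a .\tag{11}$$
The first bound holds because $\delta_a=\mathbb E[\eta(a+1)z_a\mid\mathcal F_a]$. The second is Jensen's inequality, and the third follows by coupling the sites one at a time.

We write $\langle\varphi\rangle=\sum_{a\text{ regular}}\mathbb E[w_a\varphi_a]$. For bounded $\varphi\ge0$, shifting the index of $\varphi$ by one changes this sum by at most a factor $e^\theta$ and an additive $C\mathcal R$.

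**Lemma 2.3.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all sufficiently small $\theta$,*
$$\langle r^2\rangle\le\varepsilon\langle m^4+\Delta^2\rangle+C_\varepsilon\big(\langle d\rangle+b^2Z+\mathcal R\big).$$

*Proof.* Write $(\delta_{a+1}-\delta_a)^2=\delta_{a+1}^2-\delta_a^2-2\delta_a(\delta_{a+1}-\delta_a)$. Shift the index in the first term and use (10) in the last. With (11) and Young's inequality, this gives
$$\langle(\delta_{a+1}-\delta_a)^2\rangle\le\varepsilon\langle\Delta^2\rangle+C_\varepsilon\big(\langle d+z^4\rangle+\mathcal R\big).$$
Next, $z^4/3\le(m+z)^4-m^4-4m^3z$ for all real $m,z$. At regular sites $m_a+z_a=m_{a+1}+O(\theta b)$, so $(m_a+z_a)^4\le(1+\tilde\varepsilon)m_{a+1}^4+C_{\tilde\varepsilon}b^2$. Shifting the index and using (10) again,
$$\tfrac13\langle z^4\rangle\le(\tilde\varepsilon+C\theta)\langle m^4\rangle+8\langle|m|^3\sqrt d\rangle+C_{\tilde\varepsilon}(b^2Z+\mathcal R).$$
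Bound $|m|^3\sqrt d\le\tilde\varepsilon m^4+d/\tilde\varepsilon$, and take $\tilde\varepsilon$ much smaller than $\varepsilon/C_\varepsilon$. ∎

## 3 The local inequality: Proof of Proposition 2.1

### 3.1 Reduction to a window

We have $\mathcal E=\mathbb E\Psi$, where
$$\Psi(\eta)=\sum_xw_{x-1}\log\frac{\nu_{p_{x-1}}(\eta(x))}{\nu_{v_x}(\eta(x))}.$$
Conditional probabilities on null events are chosen arbitrarily, and $\Psi=-\infty$ off the support. The time derivative of $\log\nu_{p_{x-1}}(\eta(x))$ has mean zero given $\mathcal F_{x-1}$. So, with $\nabla_y\varphi=\varphi(\eta^y)-\varphi(\eta)$,
$$\dot{\mathcal E}=\sum_y\mathbb E[\hat c_y\nabla_y\Psi]+\sum_a\mathbb E\Big[\partial_tw_a\,K(p_a,v_{a+1})-w_a\frac{m_a\,\partial_tv_{a+1}}{\chi(v_{a+1})}\Big].\tag{12}$$

Let $y=a+R$. Let $w_aY$ be the part of $\nabla_y\Psi$ that comes from $a<x\le a+2R$. The terms with $x\le a$ contribute nothing. Apply
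$$\hat c\,s\le\big(\hat c\log(\hat c/c)-\hat c+c\big)+c(e^s-1)\tag{13}$$
with $s=\nabla_y\Psi/W$. Each term with $x>a+2R$ contributes to $e^s$ a conditional likelihood ratio raised to the predictable power $w_{x-1}/W\le1$. By Jensen's inequality, these factors can be integrated out from the right, each with conditional mean at most one. Moreover, $(e^{\tau Y}-1)/\tau$ increases in $\tau$, and $w_a/W\le1/2$. Therefore
$$\sum_y\mathbb E[\hat c_y\nabla_y\Psi]\le W\mathcal C+\sum_y\mathbb E\big[2w_ac_y(e^{Y/2}-1)\big].\tag{14}$$

We now subtract a telescoping sum. Below, $E_u[\,\cdot\mid\mathcal F_x]$ means averaging the sites to the right of $x$ under $\nu_u$. Define
$$\psi_a(u)=\sum_{x=a+1}^{a+2R-1}(w_x-w_{x-1})E_u[G_y\mid\mathcal F_x],\qquad\tilde\psi_a(u,U)=w_a^{-1}E_U[\psi_a(u)\mid\mathcal F_a],$$
$$A_a(u)=\int_{v_{a+1}}^u\partial_1\tilde\psi_a(s,s)\,ds,\qquad B_a=w_{a+2R-1}G_y-\psi_a(p_a)+w_a\big(A_a(p_a)-\Gamma(v_y)\big).$$
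Here $\tilde\psi_a$ and $A_a$ are deterministic polynomials with coefficients $O(\theta)$.

Fix a regular site $a$, and condition on $\mathcal F_a$. We normalize $w_a=1$ and drop the index $a$ from $q,p,m,\delta,\Delta,r$. We write $v=v_{a+1}$ and $\vartheta=\vartheta_{a+1}$, and $\xi$ for a configuration in the window. The functions $\chi,f,\Gamma$ and their derivatives are evaluated at $v$ unless stated otherwise. Put
$$\Theta_a=2E_q[c_y(e^{Y/2}-1)]+\theta f(\partial_x\phi)K(p,v)-\frac m\chi\partial_tv-E_q[B_{a+1}-B_a].$$
The product $q(\xi)e^{Y/2}$ contains each conditional probability with a positive exponent, so it is bounded. Hence a non-regular site contributes at most $C\,\mathbb Ew_a$, and (12) and (14) give
$$\dot{\mathcal E}\le\langle\Theta\rangle+W\mathcal C+C\mathcal R .\tag{15}$$

We record some expansions. Put $\hat f=f+\frac12\theta\chi^2\Gamma''$ and $v'=v_{y+1}-v_y=O(\theta b)$. By (6),
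$$\vartheta=\theta+\tfrac12\theta^2\chi'+O(\theta^3),\qquad s_{a+1}=v+\tfrac12\theta\chi+O(\theta^2).$$
Together with (5) and $f=\chi\Gamma'$, this gives
$$\theta f(\partial_x\phi)=\vartheta\hat f+O(\theta b),\quad\partial_tv=-f'v'+O(\theta^2b),\quad v_{a+2}-v=v'+O(\theta^2b).\tag{16}$$

Let $J=E_q[w_{y-1}j_y]$. Under $\nu_v$, the factor $w_{y-1}$ tilts the density left of $y$ to $v+\theta\chi+O(\theta^2)$. So Lemma 2.2 and (11) give
$$J=\hat f+f(p)-f(v)+O(\Delta+\theta|m|+\theta^2).$$
Define $V_a$ by
$$\theta V_a=\theta f(\partial_x\phi)+\vartheta f'm-\vartheta_yJ .$$
Then $V_a=f(v)+f'm-f(p)+O(\Delta+\theta|m|+b)$. By concavity and $\theta^2\le b$,
$$-C(\Delta+b)\le V_a\le C(m^2+\Delta+b).\tag{17}$$

### 3.2 The inequality in one window

Let $H_a=\sum_\xi(\sqrt{q(\xi)}-\sqrt{q(\xi^y)})^2$. Hellinger distances decrease under taking marginals, so $\mathbb E[d_{y-1}\mid\mathcal F_a]\le H_a$.

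**Lemma 3.1.** *There is $\alpha_0>0$ such that, for small $\theta$, every regular $a$ and every $\alpha\in[0,\alpha_0]$,*
$$\Theta_a+\theta\alpha\big[2K(p,v)-\omega_a(V_a+\alpha)\big]\le-cH_a-c\theta(m^4+\Delta^2)+C\theta(r^2+b^2).$$

*Proof.* **Step 1: an exact decomposition.** Suppose that $q$ is strictly positive. Let $F=q/\nu_p$ and $F_x=E_p[F\mid\mathcal F_x]$. For an adapted sequence $\varphi$, put
$$\mathcal S(\varphi)=\sum_{x=a+1}^{a+2R}w_{x-1}(\varphi_x-\varphi_{x-1}).$$
Insert $\nu_p$ into the logarithms in $\Psi$ and use (6). This gives
$$Y=\nabla_y\mathcal S(\log F)+w_{y-1}(\xi(y)-\xi(y+1))\,k_0,\tag{18}$$
$$k_0=\vartheta_y\big(K(v_y,p)-K(v_y,v_{y+1})\big)-\log\frac{v_{y+1}(1-v_y)}{v_y(1-v_{y+1})}.$$

Martingale transforms are self-adjoint in $L^2(\nu_p)$. Hence, by (9),
$$E_p[c_y\nabla_y\mathcal S(F)]=E_p[(G_{y+1}-G_y)\mathcal S(F)]=E_q[\mathcal M_{a+1}-\mathcal M_a].$$
Here $\mathcal M_a$ is the transform of the martingale $E_p[G_{a+R}\mid\mathcal F_x]$, and the same $p$ is used in $\mathcal M_{a+1}$. Summation by parts gives
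$$\mathcal M_a=w_{a+2R-1}G_y-\psi_a(p)-w_a\Gamma(p).$$
Writing $p^*=p_{a+1}$, we conclude that $\Theta_a=I_1+I_2+I_3+I_4$, where
$$\begin{aligned}
I_1&=E_q\big[c_y(2e^{Y/2}-2-Y)\big],\\
I_2&=E_p\big[c_y\{F\,\nabla_y\mathcal S(\log F)-\nabla_y\mathcal S(F)\}\big],\\
I_3&=E_q\big[\psi_{a+1}(p^*)-\psi_{a+1}(p)-w_{a+1}(A_{a+1}(p^*)-A_{a+1}(p))\big],\\
I_4&=Jk_0+\theta f(\partial_x\phi)K(p,v)-\tfrac m\chi\partial_tv-\vartheta m\big(\Gamma(p)-\Gamma(v_y)+A_a(p)\big)\\
&\quad+(1+\vartheta m)\big(\Gamma(v_{y+1})-\Gamma(v_y)+A_a(p)-A_{a+1}(p)\big).
\end{aligned}$$

The main part of $I_4$ will be $\theta$ times
$$\mathcal T(p,v)=f(p)K(v,p)+f(v)K(p,v)-m(\Gamma(p)-\Gamma(v))=m\int_v^p\frac{\bar f(s)-f(s)}{\chi(s)}\,ds,$$
where $\bar f$ is the chord of $f$ between $v$ and $p$. The second equality uses $K(p,v)=\int_v^p(p-s)\,ds/\chi(s)$ and $\Gamma'=f/\chi$. By (A3),
$$\mathcal T\le-cm^4\ \text{ for all }p,\qquad\mathcal T=\frac{f''}{12\chi}m^4+O(|m|^5).\tag{19}$$

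**Step 2: near equilibrium.** Assume $|m|+\Delta\le\varepsilon_1$, with $\varepsilon_1$ small. By (11), all entries of $q$ are bounded below. Give $m,\theta$ degree one, and $\Delta,r,b,\alpha$ degree two. We write $\simeq$ for equality up to $\theta$ times bounded multiples of monomials that

* have degree at least five, or
* have degree four and contain $\theta$, $r$ or $b$.

By Young's inequality and $\theta^2\le b$, such an error is at most
$$\theta\big[\varepsilon(m^4+\Delta^2+\alpha^2)+C_\varepsilon(r^2+b^2)\big]\tag{20}$$
for any given $\varepsilon>0$, once $\varepsilon_1$ and $\alpha_0$ are small.

Write $\bar\xi_x=\xi(x)-p$. Regression on one binary variable gives
$$z_x=\epsilon_x+\frac{\delta_x-p_x\epsilon_x}{\chi(p_x)}(\xi(x+1)-p_x)=\frac\delta{\chi(p)}\bar\xi_{x+1}+O(r).$$
Multiplying the one-site conditional probabilities, we obtain
$$F=1+\frac\delta{\chi(p)^2}e_2+O(r),\qquad e_2=\sum_{a<i<i'\le a+2R}\bar\xi_i\bar\xi_{i'},\qquad\Delta\le C(|\delta|+r).\tag{21}$$
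Since $\nu_U/\nu_p=\prod_i(1+(U-p)\bar\xi_i/\chi(p))$, we have $E_p[j_ye_2]=\frac12\chi(p)^2f''(p)$. Therefore
$$J=\hat f+f(p)-f(v)+\tfrac12f''\delta+O\big(r+\theta|m|+\theta^2+(\theta+|m|)\Delta\big).\tag{22}$$

*The dissipation.* Let $\ell=\log(q(\xi^y)/q(\xi))=O(\Delta)$. Let $I_2^0$ be $I_2$ with all weights replaced by one. Then
$$I_2^0=E_q[c_y(\ell-e^\ell+1)]\le-\tfrac5{12}E_q[c_y\ell^2].$$
By (18), $Y=\ell+O(\theta(m^2+\Delta+b))$. Hence
$$I_1\le\tfrac13E_q[c_y\ell^2]+C\theta^2(m^4+\Delta^2+b^2).$$
Using (A1), we get $I_1+I_2^0\le-cH_a$, up to an error (20).

*The rest of $I_2$.* The difference $I_2-I_2^0$ is $\theta$ times a uniformly smooth function of $F$ that vanishes to second order at $F=1$. By (21), modulo $\simeq$ we may evaluate it at $F=1+\tau e_2$, where $\tau=\delta/\chi(p)^2$. For this $F$ we have $I_2^0=0$, and $F_x$ is unchanged by the exchange for every $x\ne y$. For any adapted $\varphi$ with this invariance, (6) gives
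$$c_y\nabla_y\mathcal S(\varphi)=\vartheta_yw_{y-1}j_y\big[v_y\varphi_y^0+(1-v_y)\varphi_y^1-\varphi_{y+1}\big],$$
where the superscript is the value of $\xi(y)$. Modulo $\simeq$, we may replace $\vartheta_yw_{y-1}$ by $\theta$, and identify $v_y$ and $v$ with $p$.

Let $S=\sum_{a<i<y}\bar\xi_i$ and $e=\sum_{a<i<i'<y}\bar\xi_i\bar\xi_{i'}$. When $\xi(y)\ne\xi(y+1)$,
$$F_y^0=1+\tau(e-pS),\quad F_y^1=1+\tau(e+(1-p)S),\quad F_{y+1}=1+\tau(e+\chi'S-\chi).$$
So the square bracket equals $\tau\chi$ for $\varphi=F$. For $\varphi=\log F$ it equals
$$\tau\chi-\tfrac12\tau^2\chi\big(S^2+2e+2\chi'S-\chi\big)+O(\tau^3).$$
We have $S^2=2e+\chi'S+(R-1)\chi$, and Lemma 2.2 gives
$$E_p[j_y]=\chi\Gamma',\qquad E_p[j_yS]=\tfrac12\chi^2\Gamma'',\qquad E_p[j_ye]=\tfrac16\chi^3\Gamma'''.$$
Collecting the terms of order $\tau^2$,
$$I_2-I_2^0\simeq\frac{\theta\delta^2}\chi\Big(\tfrac12f''-\tfrac13\chi\Gamma'''-\tfrac34\chi'\Gamma''+\tfrac{2-R}2\Gamma'\Big).\tag{23}$$

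*The term $I_3$.* Take the mean of $G_y$ with density $U$ to the left of $x$, density $s$ at $x$, and density $u$ to the right of $x$. This mean is affine in $s$. By Lemma 2.2, its slope is $\Gamma[U,u]$ if $x=y$, and zero otherwise. Hence, as polynomials,
$$\tilde\psi_a(u,U)=\theta\big[(U-v)\big((R-1)\Gamma(u)+R\,\Gamma(U)\big)+\chi(U)\Gamma[U,u]\big]+O(\theta^2).\tag{24}$$

As in (21), the law of the remaining sites given $\xi(a+1)$ is $\nu_{p^*}+\delta\,\mathsf n+O(r)$. Here $\mathsf n$ is a bounded signed measure that does not depend on $\xi(a+1)$. Since $E_q[p^*-p]=O(r)$, the last two terms contribute $O(\theta\Delta(r+\theta\Delta+\Delta^2))\simeq0$ to $I_3$. Therefore
$$I_3\simeq E_q\Big[w_{a+1}\int_p^{p^*}\big(\partial_1\tilde\psi_{a+1}(s,p^*)-\partial_1\tilde\psi_{a+1}(s,s)\big)ds\Big]\simeq\tfrac12\,\partial_1\partial_2\tilde\psi_a(v,v)\,\frac{\delta^2}\chi .$$
By (24), this is
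$$I_3\simeq\frac{\theta\delta^2}\chi\Big(\tfrac{R-1}2\Gamma'+\tfrac14\chi'\Gamma''+\tfrac1{12}\chi\Gamma'''\Big).$$
Add (23) and use $f''=\chi\Gamma'''+2\chi'\Gamma''-2\Gamma'$. The dependence on $R$ cancels, and
$$I_2-I_2^0+I_3\simeq\frac{\theta f''}{4\chi}\delta^2 .\tag{25}$$

*The term $I_4$.* We have $k_0\simeq\vartheta K(v,p)-v'/\chi$. By (24),
$$A_a(p)=\tfrac12\theta\chi\Gamma''m+O(\theta m^2+\theta^2|m|).$$
Since $\tilde\psi_{a+1}-\tilde\psi_a=O(\theta^2b)$, we also have $A_a(p)-A_{a+1}(p)\simeq\frac12\theta\chi\Gamma''v'$. So the last line of $I_4$ is $\simeq\hat fv'/\chi$. By (16) and (22), the terms containing $v'$ add up to
$$(\hat f+f'm-J)\,v'/\chi\simeq0 .$$
The other terms give
$$I_4\simeq\vartheta\Big[\mathcal T+(\hat f-f)\big(K(v,p)+K(p,v)\big)-\tfrac12\theta\chi\Gamma''m^2+\tfrac12f''\delta\,K(v,p)\Big].$$
Both $K(v,p)$ and $K(p,v)$ equal $m^2/(2\chi)+O(|m|^3)$. Hence the two middle terms cancel modulo $\simeq$. With (19) and (25), we arrive at the form (1): up to an error (20),
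$$\Theta_a\le-cH_a+\frac{\theta f''}{12\chi}\big(m^4+3m^2\delta+3\delta^2\big).$$

*The terms with $\alpha$.* Put $\mu=|f''|/2$, $\zeta=m^2+\delta$ and $\bar\alpha=\alpha/\mu$. By (22), $\theta\alpha V_a\simeq\theta\alpha\mu\zeta$. Recall that $\omega_a=10/(6\chi\mu)$. Up to an error (20), the left side of the lemma is therefore at most $-cH_a-\frac{\theta\mu}{6\chi}\mathcal Q$, where
$$\begin{aligned}\mathcal Q&=m^4-3m^2\zeta+3\zeta^2-6\bar\alpha m^2+10\bar\alpha(\zeta+\bar\alpha)\\&=\big(m^2-\tfrac32\zeta-3\bar\alpha\big)^2+\tfrac34\zeta^2+\bar\alpha\zeta+\bar\alpha^2 .\end{aligned}$$
This form is positive definite in $(m^2,\delta,\alpha)$. By the last bound in (21), it absorbs the first part of (20) when $\varepsilon$ is small. This fixes $\varepsilon_1$ and proves the lemma near equilibrium.

**Step 3: away from equilibrium.** Now let $|m|+\Delta>\varepsilon_1$. By (11), $m^4+r^2\ge c$.

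Replacing all $v_x$ by $v$ and dropping $\partial_tv$ changes $\Theta_a$ by $O(\theta b)$. We then expand in $\theta$ at fixed $q$ and $v$. Each conditional probability enters $q(\xi)e^{Y/2}$ with exponent $\frac12+O(\theta)$, so the second derivative in $\theta$ is uniformly bounded. Using (9) at order zero,
$$\Theta_a=-\sum_\xi c_y(\xi)\big(\sqrt{q(\xi)}-\sqrt{q(\xi^y)}\big)^2+\theta\,\Theta'(q,v)+O(\theta^2+\theta b).$$

The function $\Theta'$ is continuous on the closed simplex of laws $q$. Indeed, each logarithm of a conditional probability in the jump term comes with the factor $\sqrt{q(\xi)q(\xi^y)}$. The terms from $B_{a+1}-B_a$ are $q$-averages of polynomials in $p$ and $p^*$.

Step 1 gives $\Theta'(\nu_p,v)=\mathcal T(p,v)$ for $0<p<1$, and this extends to $p\in\{0,1\}$ by continuity. By uniform continuity, (11) and (19), for each $\varepsilon>0$,
$$\Theta'(q,v)\le-cm^4+\varepsilon+C_\varepsilon r^2 .$$
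Take $\varepsilon$ and $\theta$ small. Using $m^4+r^2\ge c$ and (A1), we find $c_1>0$ with
$$\Theta_a\le-cH_a-c_1\theta+C\theta(r^2+b^2).$$
The terms containing $\alpha$ are $O(\theta\alpha_0)$, and $m,\Delta$ are bounded. Decreasing $\alpha_0$ completes the proof. ∎

### 3.3 Summation

*Proof of Proposition 2.1.* Define $\beta=-\langle\omega V\rangle/Z$. By (17), $\beta$ is bounded.

We first prove (8). By (6), $c_y\nabla_yw_y=-\vartheta_yw_{y-1}j_y$. At regular sites, the space increments and the time derivative of $\omega_a$ are $O(\theta b)$. Summation by parts gives
$$\langle\omega\vartheta f'm\rangle=\sum_{a\text{ regular}}\omega_af'(v_{a+1})\,\mathbb E[w_{a+1}-w_a]=O(\theta bZ+\mathcal R).$$
Hence
$$\dot Z=\theta\langle\omega V\rangle+\sum_y\omega_y\mathbb E[(\hat c_y-c_y)\nabla_yw_y]+O(\theta bZ+\mathcal R).$$
Apply (13) with $s=\pm b\,\omega_y\nabla_yw_y/(\theta W)$, which is bounded. It shows that the sum over $y$ has modulus at most $\theta b^{-1}W\mathcal C+C\theta bZ$. This proves (8).

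Next insert Lemma 3.1 into (15), and absorb $C\theta\langle r^2\rangle$ by Lemma 2.3. For small $\theta$ and all $\alpha\in[0,\alpha_0]$,
$$\dot{\mathcal E}\le-\theta\alpha\big[2\mathcal E+(\beta-\alpha)Z\big]-c\langle d\rangle-c\theta\langle m^4+\Delta^2\rangle+C\theta b^2Z+W\mathcal C+C\mathcal R .$$
If $\beta\le\alpha_0$, take $\alpha=\beta_+$.

If $\beta>\alpha_0$, take $\alpha=0$. In this case (17) gives $Z\le C\langle\Delta+b\rangle$, and then (11) gives $Z\le C\langle r^2+b^2\rangle$. Lemma 2.3 with a small $\varepsilon$ yields $Z\le C(\langle d\rangle+b^2Z+\mathcal R)$. So the term $-c\langle d\rangle$ absorbs $2\theta\beta\mathcal E\le C\theta Z$, up to the errors already present.

In both cases,
$$\dot{\mathcal E}\le-2\theta\beta_+\mathcal E-c\theta\langle m^4+\Delta^2\rangle+C\theta b^2Z+W\mathcal C+C\mathcal R .$$
Add the derivative of $bZ$, using (8) and $\dot b\le\theta b^2$. By (17) and the Cauchy–Schwarz inequality,
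$$b|\beta|Z\le\varepsilon\langle m^4+\Delta^2\rangle+C_\varepsilon b^2Z,\qquad\mathcal G^2/Z\le C\big(\langle m^4\rangle+b^2Z+\mathcal R\big).$$
These bounds give (7). ∎

## 4 The Hopf–Lax formula on the KPZ scale: Proof of Theorem 2

For $I=[u_-,u_+]\subset(0,1)$, let $U(u)=\sqrt{(u-u_-)(u_+-u)}$. For $t\le\tau$, define
$$\Phi_{\tau,\Lambda}(t,x)=\max_{u\in I}\big[ux+(\tau-t)f(u)+\Lambda U(u)\big].$$
The maximizer is interior and equals $\partial_x\Phi$. Thus $\Phi$ is a smooth solution of $\partial_t\Phi+f(\partial_x\Phi)=0$, and
$$1/\partial_x^2\Phi=(\tau-t)|f''|+\Lambda|U''| .$$
Since $|U''|\ge c$ and $|U'''|\le C|U''|^2$, there is $C_0\ge1$ such that
$$0<\partial_x^2\Phi\le\frac{C_0}{\tau-t+\Lambda},\qquad|\partial_x^3\Phi|\le\frac{C_0}\Lambda\partial_x^2\Phi .$$
Let $\Lambda\ge2C_0/\theta$ and $1\le\kappa\le1/(2\theta)$. Then (5) and the conditions on $b$ hold with
$$b(t)=\kappa^2\theta^2+\frac{C_0}{\theta(\tau-t+\Lambda)}.\tag{26}$$

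Fix $k$ and a large integer $T$. Let $L_0=C_1T^{1/3}\log^{2/3}T$, where $C_1$ is a large constant. Set
$$\phi=\Phi_{T,2C_0L_0},\qquad M_t=\max_{x\in\mathbb Z,\,|x|\le N}(h-\phi)(t,x).$$
Only sites near $\pm N$ fail to be regular, and
$$\int_0^T\theta b\,dt\le\kappa^2\theta^3T+C\log T .\tag{27}$$

**Proposition 4.1.** *Suppose that $(h-\phi)(0,\pm N)\le M_0-cN$. Then, for $C_1$ large enough and some constant $C$,*
$$\mathbb P\big(-CL_0\log T\le M_T-M_0\le L_0\big)\ge1-2T^{-k}.$$

*Proof.* The heights at $\pm N$ are frozen, so $\mathcal R\le Ce^{\theta(M_0-cN/2)}$ throughout.

**The maximum does not rise.** Take $\theta=(\log T/T)^{1/3}$ and $\kappa=1$, with no conditioning. Start at an integer time $s$ from any configuration with $M_s\ge M_0-T^{3/2}$. Then $\mathcal G(s)\le CNe^{\theta M_s}$. By (7), (27) and Gronwall's inequality, for $s\le t\le T$,
$$\mathbb E\big[e^{\theta M_t}\mid\eta_s\big]\le CZ(t)\le C\theta^{-2}\mathcal G(t)\le T^Ce^{\theta M_s}.$$
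The exponent $C$ does not depend on $C_1$, while $\theta L_0=C_1\log T$. Take $C_1$ large, and use Markov's inequality, a union bound and Section 1.4. With probability at least $1-T^{-k}$,
$$M_t\le M_s+L_0\ \text{ for all }s\le t\le T,\qquad|M_t-M_s|\le L_0/2\ \text{ for }|t-s|\le1 .\tag{28}$$

**The maximum does not fall.** Let $n=\lceil C_2\log T\rceil$. Suppose that, with probability at least $T^{-k}$, both (28) holds and $M_T\le M_0-nL_0$. On this event, let $t_i$ be the first integer time at which $M_t\le M_0-iL_0$. Then $0=t_0<t_1<\dots<t_n\le T$, and
$$|M_t-M_0+iL_0|\le2L_0\qquad\text{for }t\in[t_i,t_{i+1}],\ 0\le i<n .\tag{29}$$

There are at most $T^n$ such sequences. So for one deterministic sequence, (29) has probability at least $T^{-n-k}$. On each unit time interval, freeze $\phi$ at the left endpoint and replace $2L_0$ by $3L_0$. This gives a larger event $\mathcal A$ of the form allowed in Section 2.1. We condition on it. By (4),
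$$\int\mathcal C\,dt\le(n+k)\log T .$$

Now take $\theta=1/L_0$ and $\kappa=C_3\log T$. On $[t_i,t_{i+1}]$ put $W=2e^{\theta M_0-i+4}$. Then $cW\le\max_xw_x\le W/2$ holds $\mathbb Q$-almost surely, and $\mathcal R\le e^{-T}W$. We claim that
$$Z\ge cW/\theta,\qquad\mathcal G\ge c\kappa W .\tag{30}$$
The first bound holds because neighboring weights differ by at most a factor $e^\theta$. For the second, use (6) to write $x\mapsto w_x$ as a martingale plus the sum of the drifts $\vartheta_{x+1}w_xm_x$. Doob's inequality and Cauchy–Schwarz give
$$cW\le\mathbb E_{\mathbb Q}\max_xw_x\le\mathcal R+C\theta\sqrt{Z\mathcal E}+C\theta\sqrt{WZ}.$$
So either $Z\mathcal E\ge cW^2/\theta^2$ or $Z\ge cW/\theta^2$. Since $\mathcal G\ge\mathcal E+\kappa^2\theta^2Z$, both cases give (30).

Combine (7), (8) and (30). The terms in $\beta$ add up to $2\theta(\beta-\beta_+)\le0$, so
$$\frac d{dt}\log\frac{\mathcal G}{Z^2}\le C\theta b+\frac C\kappa\mathcal C .$$
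At time $0$ we have $\mathcal G/Z^2\le C/Z\le Ce^{-\theta M_0}$. At time $t_n$ we have $\mathcal G/Z^2\ge\theta^2/Z\ge T^{-3}e^{n-\theta M_0}$. Integrating and using (27),
$$n\le C\log T+C\kappa^2\theta^3T+\frac C{C_3}(n+k),$$
where $C$ does not depend on $C_2$ or $C_3$. Choose $C_3\ge2C$. Since $\kappa^2\theta^3T=C_3^2/C_1^3$ is constant, this is a contradiction when $C_2$ is large. ∎

*Proof of Theorem 2.* By translation and Section 1.4, we may take $x=0$ and $t=T$ an integer. For $y<y'$ in $[-N,N]$, the density assumption gives
$$\varepsilon(y'-y)-2\varepsilon'T\le h(0,y')-h(0,y)\le(1-\varepsilon)(y'-y)+2\varepsilon'T .\tag{31}$$
Let $I_1=[\frac34\varepsilon,1-\frac34\varepsilon]$ and $I_2=[\frac12\varepsilon,1-\frac12\varepsilon]$. For $I\in\{I_1,I_2,[0,1]\}$, consider
$$y\mapsto h(0,y)-\max_{u\in I}\big(uy+Tf(u)\big).\tag{32}$$
The subtracted function is convex, with slope $u$ at $y=-Tf'(u)$.

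Put $y_1=-Tf'(1-\frac78\varepsilon)$. By (31), the value of (32) at $y\ge y_1$ is smaller than its value at $y_1$ by at least $\frac\varepsilon8(y-y_1)-2\varepsilon'T$. The symmetric statement holds on the left. So for small $\varepsilon'$, the maximum of (32) is attained in $-Tf'(I_1)$, where the three functions coincide. This maximum therefore equals $h^{\rm HL}(T,0)$. The same estimate verifies the hypothesis of Proposition 4.1.

Let $L=T^{1/3}\log^{5/3}T$. Proposition 4.1 shows that, with probability at least $1-4T^{-k}$,
$$\max_x\Big[h(T,x)-\max_{u\in I}ux\Big]=h^{\rm HL}(T,0)+O(L)\qquad\text{for }I=I_1\text{ and }I=I_2 .$$
The two expressions in square brackets differ by $\varepsilon|x|/4$. Hence a maximizer for $I_2$ satisfies $|x|\le CL$. Since $h$ is Lipschitz, $h(T,0)=h^{\rm HL}(T,0)+O(L)$. As $k$ is arbitrary, the theorem follows. ∎

## 5 Randomness ahead of the shock: Proof of Theorem 3

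Let $L=T^{1/3}\log^2T$ and $\theta=1/L$. Put $k_u(t,x)=ux-tf(u)$ and $\bar h=\max(k_\lambda,k_\rho)$. Since $D$ is bounded, $h^{\rm HL}=\bar h+O(1)$. By Theorem 2 and Section 1.4, there is an event $\mathcal A$ of the form allowed in Section 2.1, with $\mathbb P(\mathcal A)\ge1-T^{-1}$, on which for all $t\le T$,
$$|h-\bar h|\le L\ \text{ for }|x|\le N/2,\qquad|h-\bar h|\le CT\ \text{ for }|x|\le N .$$
We condition on $\mathcal A$.

Let
$$\zeta=x-\sigma T-T^{3/4}+f'(\rho)(T-t)$$
be the signed distance to the characteristic through $(T,\sigma T+T^{3/4})$. For $t\le T$, this characteristic lies at least $T^{3/4}$ to the right of $\sigma t$.

Fix a small $\varepsilon$, and take $I=[\rho-\varepsilon,\rho+\varepsilon]$ and $\Lambda=2C_0L$. Define $\phi=\max(\phi^-,\phi^+)$, where
$$\phi^-=k_\lambda+T^{1/2}+\varepsilon|x-\sigma t|,$$
$$\phi^+=k_\rho+\max_{u\in I}\Big[(u-\rho)\zeta+(2T-t)\big(f(u)-f(\rho)-f'(\rho)(u-\rho)\big)+\Lambda U(u)\Big].$$
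Up to an additive constant, $\phi^+$ is a translate of $\Phi_{2T,\Lambda}$. It satisfies
$$c\min(\zeta^2/T,|\zeta|)\le\phi^+-k_\rho\le C(\zeta^2/T+L).$$
Take $b$ from (26) with $\tau=2T$ and $\kappa=1$, so that $\theta b\le C/T$.

For $x\ge\sigma t+CT^{1/2}$ we have $\phi=\phi^+$. For all other $x$ we have $\phi-\bar h\ge cT^{1/2}$, and for $|x|\ge N/2$ we have $\phi-\bar h\ge cN$. It follows that we may take $W$ constant, and that
$$\mathcal R\le e^{-T^{1/7}},\qquad Z\le C\sqrt{LT}.$$
Thus (7) and (4) give
$$\dot{\mathcal G}\le-\frac{c\,\mathcal G^2}{L^{3/2}T^{1/2}}+\frac CT\mathcal G+\mathsf e(t),\qquad \mathsf e\ge0,\qquad\int_0^T\mathsf e\,dt\le1 .$$

Let $\mathcal G_*=C'L^{3/2}T^{-1/2}\ge1$, with $C'$ large. While $\mathcal G\ge\mathcal G_*$, half of the negative term absorbs $C\mathcal G/T$. Integrating the resulting inequality for $1/\mathcal G$ shows that $\mathcal G\le\mathcal G_*$ at some time before $T$. After that time it cannot exceed $\mathcal G_*+1$. Hence
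$$\mathcal E(T)\le CL^{3/2}T^{-1/2}.$$

At time $T$, on the interval $|\zeta|\le\sqrt{LT}$, we have $w_x\ge c$ and $|v_x-\rho|\le C\sqrt{L/T}$. So the average of $\mathbb E_{\mathbb Q}K(p_x,\rho)$ over this interval is at most $CL/T$. It therefore contains an interval $\mathcal J$ of $\lfloor T^{2/3}\log^{-3}T\rfloor$ sites with
$$\sum_{x\in\mathcal J}\mathbb E_{\mathbb Q}K(p_{x-1},\rho)\le\frac C{\log T}.$$
By the chain rule, the left side is the mean relative entropy, with respect to $\nu_\rho$, of the law of $\eta_T|_{\mathcal J}$ given all sites to its left. In the segment process, these sites determine the heights to the left of $\mathcal J$. Pinsker's inequality proves the claim under $\mathbb Q$. Removing the conditioning and returning to the process on $\mathbb Z$ changes the law by $o(1)$ in total variation. ∎
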